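\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb}
\usepackage[margin=25mm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}{Lemma}
\newcommand{\zz}{\mathbb Z}
\newcommand{\rr}{\mathbb R}
\newcommand{\cp}{\mathbb{CP}}
\newcommand{\s}{\mathfrak s}
\newcommand{\kk}{\mathsf k}
\newcommand{\cX}{\mathcal X}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cU}{\mathcal U}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\Symp}{Symp}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Arf}{Arf}

\begin{document}

\title{From knotted spheres to non-symplectic loops}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every closed simply-connected symplectic $4$-manifold with
$b^+\equiv 3 \bmod 4$ whose canonical class is not divisible by $4$ has a loop of
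diffeomorphisms that cannot be deformed into the symplectomorphism group.
No assumption is made about embedded spheres or complex structures.
\end{abstract}

\maketitle

\section{Introduction}
Let $(X,\omega)$ be a closed connected symplectic $4$-manifold which satisfies
\begin{equation}\label{eq:assumptions}
b_1(X)=0,\qquad b^+(X)\equiv 3 \bmod 4,\qquad
c_1(X,\omega)|_{\pi_2(X)}\not\equiv 0 \bmod 4 .
\end{equation}
If $X$ is simply-connected, the last condition says that the canonical class is not
divisible by $4$, and it is automatic unless $X$ is spin. Here is our main result.

\begin{theorem}\label{thm:main}
If \eqref{eq:assumptions} holds, then there is an epimorphism
$\pi_1(\Diff(X))\to\zz_2$ which vanishes on the image of $\pi_1(\Symp(X,\omega))$.
In particular, $\pi_1(\Symp(X,\omega))\to\pi_1(\Diff(X))$ is not onto.
\end{theorem}

For example, the theorem applies to every symplectic manifold homeomorphic to
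$(4k+3)\cp^2\#\,l\,\overline{\cp}{}^2$. Among these are all simply-connected non-spin complex
surfaces of odd geometric genus, and the small exotic manifolds with $b^+=3$ constructed
in \cite{AP}. By Moser's fibration, for each manifold satisfying \eqref{eq:assumptions}
the space of symplectic forms isotopic to $\omega$ has non-trivial fundamental group.

\smallskip
Our loops are obtained by carrying one diffeomorphism around $X$. We describe a
knotted $2$-sphere in $S^4$, with exterior $Q$, and a diffeomorphism $\psi$ of $Q$ which is the
identity near $\partial Q$. Place $Q$ in a ball in $X$. Let $A\in H_2(X;\zz)$ be a class of
even square in the image of $\pi_2(X)$. One can move $Q$ through $X$ and bring it back
to its initial position in such a way that a meridian of the knot sweeps out $\pm A$.
Transporting $\psi$ along this motion gives a loop $\ell_A$ in $\Diff(X)$.
The construction starts from a loop of embedded circles, which exists by general position,
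so $A$ does not have to be represented by an embedded sphere.

Call a spin$^c$ structure \emph{odd} if its Seiberg-Witten moduli space has expected dimension
zero and its Seiberg-Witten invariant is odd. By Taubes \cite{T}, the canonical
spin$^c$ structure of a symplectic form is odd when $b^+>1$. Write $\cX_\ell\to S^2$ for the bundle
with clutching loop $\ell$.

\begin{theorem}\label{thm:formula}
Let $X$ be a closed connected oriented smooth $4$-manifold with $b_1(X)=0$ and
$b^+(X)\equiv 3\bmod 4$. Every odd spin$^c$ structure $\s$ on $X$ determines a homomorphism
$\kk_\s\colon\pi_1(\Diff(X))\to\zz_2$ with the following properties.
\begin{enumerate}
\item[(a)] $\kk_\s(\ell_A)=\tfrac12\langle c_1(\s),A\rangle \bmod 2$.
\item[(b)] Suppose $\cX_\ell$ carries a family of fiberwise symplectic forms with canonical
spin$^c$ structure $\s$. If these forms are cohomologous, or if $b^+(X)>3$, then
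$\kk_\s(\ell)=0$.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{cor:bundle}
Let $X$ be as in Theorem \ref{thm:formula}. If $b^+(X)>3$ and the universal cover of $X$ is
not spin, then some smooth $X$-bundle over $S^2$ has no fiberwise symplectic
structure and no fiberwise complex structure inducing the given orientation.
\end{corollary}

The number $\kk_\s(\ell)$ is the Arf invariant of the parameterized moduli space of
$\cX_\ell$, which is a spin surface. For a symplectic bundle this surface is a sphere.
For $\ell_A$ it acquires tori with the non-bounding spin structure, because $\psi$ comes from
a symmetry of the Brieskorn sphere $\Sigma(2,3,7)$ which exchanges its two irreducible monopoles.
Spin structures on moduli spaces were studied by Sasahira \cite{Sas}, as a way of reading the
Bauer-Furuta invariant \cite{BF}; for related invariants of families see
\cite{KM,BK,Bar3}. The same symmetry of $\Sigma(2,3,7)$ underlies Miyazawa's knotted surfaces
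\cite{Miy}. Our choice of it was suggested by his work and by the exotic diffeomorphism of $S^4$
of Kang, Park and Taniguchi \cite{KPT}, although we use no results from these two papers.
Producing diffeomorphisms by moving a circle around a sphere goes back to Wall \cite{Wall}.

\smallskip
Beyond rational and ruled surfaces, the first non-symplectic loops on closed $4$-manifolds
were found by Smirnov \cite{Sm}. He built them from the Atiyah flop and detected them by
Kronheimer's method \cite{K}. Baraglia \cite{Bar2} showed that $\pi_1(\Diff(K3))$ has infinite rank.
Lin \cite{Lin} then found non-symplectic loops on every closed
symplectic $4$-manifold containing a smoothly embedded sphere of square $-1$ or $-2$. He
also recorded the expectation that $\Symp(X,\omega)\to\Diff(X,[\omega])$ is seldom or never a
homotopy equivalence. All of these loops come from spheres of square $-1$ or $-2$, and
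there is no general way to produce such a sphere in a minimal symplectic manifold.

Theorem \ref{thm:main} appears to be the first result on this problem whose hypotheses involve
only the homotopy type of $X$ and the class $c_1$. The loops are new even on surfaces which admit flops:
a flop bundle is fiberwise K\"ahler, so for $b^+>3$ it lies in the kernel of the homomorphism
$\kk_\s$ of the canonical spin$^c$ structure.
We do not settle the problem for all symplectic $4$-manifolds. Our invariant is not defined
when $b^+\equiv1\bmod 4$, and it vanishes on our loops when $c_1$ is divisible by $4$.

\section{A Kervaire invariant for families}\label{sec:family}
We begin with an abstract setting, which is flexible enough for the deformations of
\S\,\ref{sec:excision}. Let $B$ be a compact connected oriented manifold of dimension $2$ or $3$.
Let $\cE,\cF\to B$ be complex Hilbert bundles, and $D\colon\cE\to\cF$ a family of
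complex-linear Fredholm operators of index $n$. A \emph{model} is a smooth fiber-preserving map
\[
\Phi=(D+c,\,w)\colon \cU\to\cF\times\rr^b ,
\]
defined on an $S^1$-invariant open set $\cU\subset\cE$, such that $\Phi$ is $S^1$-equivariant
(the action on $\rr^b$ is trivial), the fiberwise derivative of $c$ is compact,
and $\Phi^{-1}(0)$ is compact. A homotopy of models is a model over $B\times[0,1]$.
The fiberwise product of two models is a model.

Suppose that $n$ is even, that $b=2n-1$, and that $\Phi^{-1}(0)$ misses the zero section.
After a small equivariant perturbation, $\widetilde M=\Phi^{-1}(0)$ is cut out transversally.
Then $M=\widetilde M/S^1$ is a compact manifold of the same dimension as $B$. We call $\Phi$
\emph{admissible} if, in addition, the projection $p\colon M\to B$ has odd degree.

Along $\widetilde M$, consider the linear maps
\[
(1-s)(D,0)+s\,d\Phi\colon\ TB\oplus\cE\to\cF\oplus\rr^b,\qquad s\in[0,1].
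\]
Choose, over $\widetilde M$, an invariant complex subbundle $W\subset\cF$ of finite rank such
that all these maps are transverse to $W\oplus\rr^b$, and put $V=D^{-1}(W)$. The preimages of
$W\oplus\rr^b$ form a vector bundle over $\widetilde M\times[0,1]$. Comparing its ends gives
an equivariant isomorphism
\begin{equation}\label{eq:stable}
T\widetilde M\oplus W\oplus\rr^b\cong TB\oplus V ,
\end{equation}
well defined up to homotopy and stabilization. Dividing by $S^1$, we get
$TM\oplus\overline W\oplus\rr^{b+1}\cong TB\oplus\overline V$, where
\[
\det\overline V\otimes(\det\overline W)^{-1}=p^*\det(\ind D)\otimes L^{n}
\]
and $L$ is the line bundle associated with $\widetilde M\to M$. Thus $M$ is oriented. As $n$ is
even, a spin structure on $B$ and a square root of $\det(\ind D)$ determine a spin
structure on $M$. Other choices change it by an element of $p^*H^1(B;\zz_2)$.

Let $\Phi$ be admissible and $B$ a closed surface. Then $0=w_2(M)=p^*c_1(\ind D)\bmod 2$,
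and $p$ has odd degree, so the square root exists (compare \cite{BK}). Let
$q\colon H_1(M;\zz_2)\to\zz_2$ be the quadratic form of the spin structure. Since
$p_*p^!$ is the identity, there is an orthogonal splitting
\[
H_1(M;\zz_2)=p^!H_1(B;\zz_2)\oplus\ker p_* .
\]
The restriction of $q$ to $\ker p_*$ is unaffected by classes from $H^1(B;\zz_2)$. Set
\[
\kk(\Phi)=\Arf\,(q|_{\ker p_*})\in\zz_2 .
\]

\begin{lemma}\label{lem:bordism}
Let $\Phi$ be an admissible model over a $3$-manifold $C$, and suppose that $\det(\ind D)$
has a square root. Then the sum of $\kk(\Phi|_B)$ over the components $B$ of $\partial C$ is zero.
\end{lemma}

\begin{proof}
We use $\zz_2$ coefficients. Now $M$ is a spin $3$-manifold, so the form $q$ of $\partial M$
vanishes on the Lagrangian subspace $\ker(H_1(\partial M)\to H_1(M))$. Hence $\Arf(q)=0$. The map $p^!$ sends the
Lagrangian subspace $\ker(H_1(\partial C)\to H_1(C))$ into the previous one. Hence
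$\Arf(q\circ p^!)=0$ too. The sum in question is the difference of these two invariants.
\end{proof}

In particular, $\kk(\Phi)$ is independent of the perturbation and invariant under homotopies
whose zeros miss the zero section. It vanishes if $B=T^2$ and $\Phi$ is pulled back from one
circle factor, because then $\Phi$ extends over a solid torus. Say that a model $\Psi$ with $b=0$ is
\emph{trivial} if $\Psi^{-1}(0)$ is the zero section and the fiberwise derivative of $\Psi$
there is invertible and equal to its linear part. Such a factor changes neither $M$ nor
\eqref{eq:stable}, so
\begin{equation}\label{eq:trivial}
\kk(\Phi\times\Psi)=\kk(\Phi)\qquad\text{for trivial }\Psi .
\end{equation}

\smallskip
We now put the Seiberg-Witten equations in this form; see \cite{Nic,LL} for the standard
analysis. Take a closed Riemannian spin$^c$ $4$-manifold with a reference connection $A_0$ and its
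Dirac operator $D$. For a real $1$-form $a$ and a positive spinor $\varphi$, the equations are
\begin{equation}\label{eq:sw}
D\varphi+i\,a\cdot\varphi=0,\qquad d^+a=\sigma(\varphi)+\eta ,
\end{equation}
where $\sigma$ is scaled so that $\langle i\,\sigma(\varphi)\cdot\varphi,\varphi\rangle=|\varphi|^4$.
Let $\Delta=d^*d$, and let $F_0$ be the curvature of $A_0$ on the determinant line. The first equation
and the Weitzenb\"ock formula give
\begin{equation}\label{eq:weitz}
\tfrac12\Delta|\varphi|^2\le-\tfrac14\,\mathrm{scal}\,|\varphi|^2
-\tfrac12\langle F_0^+\cdot\varphi,\varphi\rangle-\langle i\,d^+a\cdot\varphi,\varphi\rangle .
\end{equation}

Let $\xi_1,\dots,\xi_b$ be closed $2$-forms whose classes are a basis of a maximal positive
subspace of $H^2$, and set $j(v)=\sum v_i\,\xi_i^+$ for $v\in\rr^b$. The cup product pairs
any two maximal positive subspaces perfectly. Therefore $j(\rr^b)$ is a complement to the image
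of $d^+$, for every metric. So there are unique linear maps $G$ and $\pi$ on self-dual forms such that
\begin{equation}\label{eq:split}
d^+G\zeta+j\pi\zeta=\zeta
\end{equation}
and $G\zeta$ is coexact. Define
\begin{equation}\label{eq:model}
\Phi(\varphi)=\bigl(D\varphi+i\,(G\zeta)\cdot\varphi,\ \pi\zeta\bigr),\qquad
\zeta=\sigma(\varphi)+\eta ,
\end{equation}
as a map from $L^2_3$ to $L^2_2\times\rr^b$. Its zeros are the solutions of \eqref{eq:sw} with $a$ coexact.
They are uniformly bounded by \eqref{eq:weitz} and the maximum principle, and they form a compact set by
elliptic regularity. If $b_1=0$, then $\Phi^{-1}(0)/S^1$ is the usual moduli space.
Unless stated otherwise we take $\eta=\xi_1^+$ if $b>0$, and $\eta=0$ if $b=0$. In the first case
$\pi\eta=e_1$, so $\Phi(0)\ne0$.

A bundle of spin$^c$ $4$-manifolds thus gives a model. Its homotopy class does not depend on the metrics,
on $A_0$, or on the forms $\xi_i$ within their classes, since these vary in convex sets.
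As usual for families, smoothness refers to local trivializations of the bundle. This causes no
trouble, because the zeros of $\Phi$ are smooth, and $W$ and the perturbations can be taken to consist of smooth sections.

From now on, $X$ and $\s$ are as in Theorem \ref{thm:formula}, and $x_1,\dots,x_b$ is a fixed
basis of a maximal positive subspace of $H^2(X;\rr)$. The Dirac index $n=(b+1)/2$ is even. Let $\cX\to B$
be an $X$-bundle whose monodromy preserves $\s$ and acts trivially on $H^2(X;\rr)$. If $H^3(B;\zz)=0$, then $\s$
extends to the vertical tangent bundle, uniquely up to a line bundle from $B$; see \cite{Bar1}.
Take $[\xi_i]=x_i$ on each fiber. The resulting model $\Phi$ is admissible, since the degree of $p$ is
the Seiberg-Witten invariant of $\s$. For a closed surface $B$ we write
\[
\kk_\s(\cX)=\kk(\Phi).
\]
Twisting by a line bundle from $B$ changes neither $M$, $\overline V$, $\overline W$ nor the set of
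spin structures obtained on $M$, so this is well defined. Put $\kk_\s(\ell)=\kk_\s(\cX_\ell)$.
Lemma \ref{lem:bordism}, applied to $S^3$ minus three balls, shows that $\kk_\s$ is a homomorphism on
$\pi_1(\Diff(X))$.

\section{Seiberg-Witten for symplectic bundles}\label{sec:symp}
Let $\omega$ be a symplectic form with a compatible almost-complex structure and the associated
metric. The canonical spin$^c$ structure has a distinguished unit spinor $\varphi_0$ and a connection
$A_0$ with $D\varphi_0=0$. The form $\sigma(\varphi_0)$ is a non-zero constant multiple of $\omega$.

\begin{theorem}[Taubes \cite{T,T2}; see {\cite[\S\,3.3]{Nic}}]\label{thm:taubes}
For $\eta=-r\sigma(\varphi_0)$ and $r$ large, $(0,\sqrt r\,\varphi_0)$ is the only solution of \eqref{eq:sw}
up to gauge, and it is regular. The lower bound on $r$ is uniform in compact families.
\end{theorem}

\begin{lemma}\label{lem:vanish}
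Property {\rm(b)} of Theorem \ref{thm:formula} holds.
\end{lemma}

\begin{proof}
Choose fiberwise compatible almost-complex structures, and let $\eta$ be as in
Theorem \ref{thm:taubes}. The parameterized moduli space is regular and diffeomorphic to $S^2$, so
its invariant is zero. It remains to join $\eta$ to $\xi_1^+$ through perturbations with $\pi\eta\neq0$.

If $\beta$ is a closed form, then $\pi(\beta^+)$ depends only on $[\beta]$. It is non-zero when
$[\beta]^2>0$, since otherwise $\beta-dG\beta^+$ would be anti-self-dual. So $\pi\eta$ is a map
$S^2\to\rr^b-\{0\}$. If $b>3$, this map is null-homotopic. If $[\eta]$ is constant, a path
from $[\eta]$ to $x_1$ through classes of positive square gives a null-homotopy.
In either case, let $y_s$ be a homotopy from $\pi\eta$ to $e_1$. Then
$(1-s)(\eta-j\pi\eta)+j(y_s)$ is the required path.
\end{proof}

\section{The loops}\label{sec:loops}
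Let $E$ be the exterior of the figure-eight knot, with meridian $\mu$ and longitude $\lambda$.
It is classical that the Dehn filling $Y$ of $E$ along $\mu+\lambda$ is the Brieskorn homology sphere
$\Sigma(2,3,7)$, the unit tangent bundle of the hyperbolic orbifold $S^2(2,3,7)$.
The reflection of this orbifold induces an orientation-preserving involution $\iota$ of $Y$ which
reverses the fibers. The mapping class group of $Y$ has order two and is generated by $\iota$; see \cite{BO}.

\begin{lemma}\label{lem:rho}
The involution $\iota$ is isotopic to a diffeomorphism $\rho$ supported in the interior of $E$.
\end{lemma}

\begin{proof}
The group $\pi_1(E)$ is generated by the meridians $a,b$ of the two bridges. Like every
two-bridge knot, the figure-eight knot has a symmetry which preserves the orientations of $S^3$ and of the
knot and exchanges $a$ with $b$. It acts trivially on $H_1(\partial E)$, so we may isotope it on
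$E$ to be the identity near $\partial E$. Let $\rho$ be its extension to $Y$. It suffices to show that
exchanging $a$ and $b$ is not an inner automorphism of $\pi_1(Y)$.

Map $\pi_1(Y)$ onto the $(2,3,7)$ triangle group in $PSL_2(\rr)$, and lift the resulting
representation of $\pi_1(E)$ to $SL_2(\rr)$. Put $x=\tr a=\tr b$ and $y=\tr ab$. Every irreducible
representation of $\pi_1(E)$ satisfies Riley's equation \cite{Ril}, which in these variables is
\[
x^2(y-2)=y^2-y-1 .
\]
Hence $\tr[a,b]=2x^2+y^2-x^2y-2=y-1$. Suppose $y\le2$. Then $\tr[a,b]<2$, which in $SL_2(\rr)$ forces $a$
to be hyperbolic. So $y^2-y-1\le4(y-2)$, that is, $y^2-5y+7\le 0$, which is impossible. Thus $y>2$.
By the Cayley-Hamilton identity, the matrix $g=a-b^{-1}$ satisfies
\[
ga=bg,\qquad gb=ag,\qquad \det g=2-y<0 .
\]
The triangle group has trivial centralizer in $PGL_2(\rr)$. So no element of $PSL_2(\rr)$
exchanges $a$ and $b$ by conjugation.
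\end{proof}

Set $Z=S^1\times Y=(S^1\times E)\cup(T^2\times D^2)$. We write $t$ both for the coordinate on the first
factor and for the class of that circle. The classes
\[
m=\mu+\lambda,\qquad l=t-\mu,\qquad\lambda
\]
form a basis of $H_1(S^1\times\partial E)$. The $2$-torus generated by $m$ and $l$ acts on
$T^2\times D^2$. The orbit space is an annulus, and the $m$-circles collapse over its inner boundary. Let
$\gamma$ be the orbit over a point of the inner boundary. It has an invariant neighborhood $S^1\times D^3$, on which $l$
rotates the first factor, $m$ rotates the second, and $t$ is the first projection. Let $Q\subset Z$ be the complement
of this neighborhood. Then
\[
\psi=\mathrm{id}_{S^1}\times\rho
\]
is supported in the interior of $Q$. The next lemma is a standard use of Montesinos twins \cite{Mon}.

\begin{lemma}\label{lem:sphere}
Surgery on $\gamma$ gives $Q\cup(D^2\times S^2)\cong S^4$.
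\end{lemma}

\begin{proof}
After surgery, $T^2\times D^2$ becomes the following manifold. Take the product of the $2$-torus with the annulus,
divide the inner boundary of the annulus into two arcs, and collapse $m$ over one arc and $l$ over the other. This description is
symmetric in $m$ and $l$. Hence $Q\cup(D^2\times S^2)$ is also obtained by filling $S^1\times E$ along $l$ and then
doing surgery on a circle in the class $m$.

Let $\theta\colon E\to S^1$ have degree one on $\mu$. The diffeomorphism $(t,z)\mapsto(t+\theta(z),z)$ of
$S^1\times E$ sends $l$ to $-\mu$ and $m$ to $t+\mu+\lambda$. So the filling along $l$ is $S^1\times S^3$, and $m$
generates its fundamental group. A circle in this class is isotopic to $S^1\times\mathrm{pt}$, and surgery on
it gives $S^4$ for either framing.
\end{proof}

Let $Q_0=S^1\times D^3$. Identify $\partial Q$ with $\partial Q_0$ by the above framing
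followed by a reflection of $S^2$, so that the boundary orientations agree. Then
\[
Z=\overline Q_0\cup Q,\qquad S^1\times S^3=\overline Q_0\cup Q_0 .
\]
Embed $Q_0$ in the standard way in a ball $O\subset X$, and let $N$ be the complement of its interior in $X$. Put
\[
X'=N\cup Q,\qquad O'=(O\cap N)\cup Q .
\]
By Lemma \ref{lem:sphere}, $O'$ is $S^4$ minus a ball. So there is a diffeomorphism $X'\cong X$ which is the
identity outside $O'$. We fix one and use it to identify $X'$ with $X$.

Let $A$ be a class of even square in the image of $\pi_2(X)$. Choose a loop of maps $S^1\to X$, starting at
the core of $Q_0$, which sweeps out a torus in the class $A$. By general position, all these maps can be taken to be embeddings.
Their normal bundles form an oriented bundle of rank $3$ over the torus. It is trivial, because its $w_2$ equals
$A^2\bmod 2$. After composing with a map pulled back from the circle, a trivialization agrees with the given framing
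of the initial circle. We obtain a loop of embeddings $e_u\colon Q_0\to X$, $u\in[0,1]$, based at the inclusion.
Extend it to an isotopy of $X$ starting at the identity. We may assume that the end of this isotopy
is the identity near $Q_0$. It then restricts to a diffeomorphism $f$ of $N$ which is the identity near $\partial N$.

Extend $f$ and $\psi$ by the identity to $X'$. They have disjoint supports, so they commute. By the disk theorem, there is
an isotopy $f_s$ of $X'$ from $f$ to a diffeomorphism $f'$ which is the identity near $O'$. Then $f'$ commutes with $\psi$ as well, and
\begin{equation}\label{eq:loop}
\ell_A=\bigl\{f_s\,\psi\,f_s^{-1}\psi^{-1}\bigr\}_{s\in[0,1]}
\end{equation}
is a loop in $\Diff(X)$ based at the identity. Theorem \ref{thm:formula} holds for any choices in this construction.

\section{Seiberg-Witten for $S^1\times\Sigma(2,3,7)$}\label{sec:seifert}
Give $Y$ the metric $\alpha^2+g_{\rm hyp}$, where $\alpha$ is a constant curvature connection form of the Seifert
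fibration. Then $\iota$ is an isometry and $\iota^*\alpha=-\alpha$. Mrowka, Ozsv\'ath and Yu solved the three-dimensional
Seiberg-Witten equations for this metric, using a Dirac operator $D_Y$ which differs from the Riemannian one by a real
constant. For $\Sigma(2,3,7)$ their result is as follows.

\begin{theorem}[{\cite[Theorem 1 and \S\,5]{MOY}}]\label{thm:moy}
Up to gauge, there are one reducible and two irreducible solutions on $Y$. The operator $D_Y$ at the reducible solution is
invertible. The irreducible solutions are non-degenerate. Their spinors lie in the two eigenbundles of
Clifford multiplication by $\alpha$, one in each.
\end{theorem}

A lift $\tilde\iota$ of $\iota$ to the spinor bundle preserves the equations and exchanges the two eigenbundles.
Hence it exchanges the two irreducible solutions.

Let $T^2$ have coordinates $u,v\in\rr/\zz$. Consider the $Z$-bundle over $T^2$ whose monodromy is trivial in the
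$u$-direction and is $\psi$ in the $v$-direction. Give $Z$ the product spin structure, and lift $\psi$ to it so that the lift is the
identity outside $S^1\times E$. Let $\Lambda$ be a line bundle of degree $d$ on the torus with coordinates $(u,t)$.
Twist the spin structure by $\Lambda$, and let $\Phi_Z$ be the resulting model \eqref{eq:model}. It has $n=b=0$.

\begin{lemma}\label{lem:local}
After a homotopy, $\Phi_Z$ has invertible linear part and is transverse to zero, and its zero set consists of the
zero section and $|d|$ tori $T_i$. If $d=0$, the resulting model is trivial. Moreover:
\begin{enumerate}
\item[(a)] The map $H_1(T_i;\zz_2)\to H_1(T^2;\zz_2)$ is zero.
\item[(b)] Stably frame $T_i$ by \eqref{eq:stable}, using the translation-invariant framing of $T^2$ and
identifying $V$ with $W$ by the linear part. The resulting spin structure has Arf invariant $1$.
\end{enumerate}
\end{lemma}

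\begin{proof}
By Lemma \ref{lem:rho}, we may take the monodromy to be $\mathrm{id}\times\iota$ and use the product metric.
Choose a connection on $\Lambda$ whose holonomy along the $t$-circle is $h(u)=-e^{\pm2\pi i d u}$.
Add the constant term of $D_Y$ to the Dirac operator by a linear homotopy. This contributes to the Weitzenb\"ock formula a term bounded by
$C|\nabla\varphi||\varphi|$. It is absorbed by $|\nabla\varphi|^2$ and a multiple of $|\varphi|^2$, so the zero set stays compact.

The linear part is now $\nabla_t+D_Y$. It is invertible, since $\nabla_t$ is skew-adjoint and commutes with the
invertible self-adjoint operator $D_Y$. A monopole on $Z$ is a closed gradient line of the Chern-Simons-Dirac
functional, which is real-valued because $b_1(Y)=0$. So it is gauge equivalent to the pull-back of a solution on $Y$.
Such a pull-back can be gauged to the form $A_0+ia$, with $a$ coexact, exactly when $h(u)=1$. This happens for $|d|$
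values $u_i$. Over $(u_i,v)$, the non-zero zeros of $\Phi_Z$ form two $S^1$-orbits.

At an irreducible pull-back, the gauge-fixed linearization of the Seiberg-Witten equations is $\partial_t+H$, where
$H$ is self-adjoint and, by Theorem \ref{thm:moy}, invertible. So the linearization is invertible. The model $\Phi_Z$ omits the
harmonic direction $dt$, but this direction is supplied by varying $u$, as $h'(u_i)\ne0$. This proves transversality.

The monodromy $\tilde\iota$ exchanges the two orbits. So they sweep out a single torus $T_i$, which is a circle bundle
over the connected double cover of $\{u_i\}\times S^1$. This gives (a).

We have $\tilde\iota^2=\pm1$. Multiplying the monodromy by $\sqrt{-1}$ gives an isomorphic model, by
equivariance, so we may assume $\tilde\iota^2=1$. Then
\[
T_i=\bigl\{(u_i,v,e^{i\vartheta}\varphi)\ :\ v\in\rr/2\zz,\ \vartheta\in\rr/2\pi\zz\bigr\}
\]
for a fixed zero $\varphi$, and along $T_i$ the model is independent of $v$. Take $W$ to be a fixed complex
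subspace, and frame $TT_i$ by $\partial_v,\partial_\vartheta$. By equivariance, the isomorphism \eqref{eq:stable} at $(v,\vartheta)$ is
\[
(1\oplus e^{i\vartheta})\circ I\circ(1\oplus e^{-i\vartheta}),
\]
where $I$ is a fixed automorphism of $\rr^2\oplus W$. Up to translation by $I$, this loop is homotopic to the product of a loop in
$GL(\rr^2\oplus W)$ with its inverse, so it is null-homotopic. Thus $T_i$ has the translation-invariant spin structure,
whose Arf invariant is $1$.
\end{proof}

\section{Excision along $S^1\times S^2$}\label{sec:excision}
Let $g$ be a diffeomorphism of $N$ which is the identity near $\partial N$, and let $g_0$ be its extension by the identity
to $X=N\cup Q_0$. Assume that $g_0$ preserves $\s$ and acts trivially on $H^2(X;\rr)$. Fix an extension of $\s$ to the
mapping torus of $g_0$. Give $Q_0$ the spin structure which agrees with that of $Q$ on the boundary. On
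$S^1\times Q_0$, the extension of $\s$ is this spin structure twisted by a line bundle $\Lambda$ pulled back from the $(u,t)$-torus.

Form four bundles over $T^2$, with fibers
\begin{equation}\label{eq:four}
X'=N\cup Q,\quad S^1\times S^3=\overline Q_0\cup Q_0,\qquad X=N\cup Q_0,\quad Z=\overline Q_0\cup Q .
\end{equation}
The monodromy is $g$ on $N$ in the $u$-direction, $\psi$ on $Q$ in the $v$-direction, and the identity otherwise.
Use the extension of $\s$ on $N$, and the spin structures twisted by $\Lambda$ on the other three pieces.
Denote the first bundle by $\cX_g$. Its spin$^c$ structure restricts to $\s$ on a fiber, since it does so outside a ball.

The maps from $H^2(N,\partial N;\rr)$ to $H^2(X;\rr)$ and to $H^2(X';\rr)$ are onto and have the same kernel, the image of
$H^1(\partial N;\rr)$. So the monodromy of $\cX_g$ acts trivially on $H^2(X';\rr)$. We may also choose one family of forms
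$\xi_i$, supported in the interior of $N$, representing $x_i$ in both $X$ and $X'$. Let
$\Phi_{X'},\Phi_{S^1\times S^3},\Phi_X,\Phi_Z$ be the models of the four bundles.

\begin{theorem}\label{thm:excision}
$\kk_\s(\cX_g)=\kk(\Phi_X\times\Phi_Z)$.
\end{theorem}

The proof adapts Bauer's device of permuting necks \cite{Bau}, carried over to families of connected sums by
Tomlin \cite{Tom}. For numerical family invariants, surgery along circles was treated by Qiu \cite{Qiu}.

Let $P$ be one of the pieces $N,Q,Q_0,\overline Q_0$. Choose fiberwise metrics on $P$ which, on a collar of the boundary,
are the product of an interval, the $t$-circle and the unit sphere. On the collar, let the forms $\xi_i$ vanish, and let $A_0$ be
the spin connection twisted by a connection on $\Lambda$, the same for all pieces. Then $\mathrm{scal}=2$ and $F_0=0$ there.
Let $\widehat P=P\cup([0,\infty)\times S^1\times S^2)$. For $P\ne N$ we have $b=0$ and $j=0$.

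\begin{lemma}\label{lem:cylinder}
There are linear maps $G_P,\pi_P$, smooth in $(u,v)$, which send a self-dual form $\zeta$ supported in $P$ to a
$1$-form on $\widehat P$ and to a vector in $\rr^b$, such that
\[
d^+G_P\zeta+j\pi_P\zeta=\zeta,\qquad d^*G_P\zeta=0,\qquad \pi_Pj=\mathrm{id},\qquad
\sup_{\widehat P}|G_P\zeta|+|\pi_P\zeta|\le C\sup|\zeta| .
\]
\end{lemma}

\begin{proof}
Let $\tau$ be the coordinate along the end, and let $\delta>0$ be small. The operator
$d^*+d^+\colon e^{\delta\tau}L^5_1\to e^{\delta\tau}L^5$ is Fredholm \cite{LM}. Its cokernel is dual to the space of
exponentially decaying solutions of the adjoint equation. The function component of such a solution is harmonic, hence zero, and
what remains is a closed self-dual form $\beta$. Write $\beta=\beta_c+d\nu$, with $\beta_c$ compactly supported and $\nu$
exponentially decaying. Then
\[
\int\beta_c\wedge\beta_c=\|\beta\|^2_{L^2},\qquad\int\beta_c\wedge\xi_i=\langle\beta,\xi_i^+\rangle_{L^2}.
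\]
Since $b^+(P)=b$, a form $\beta$ orthogonal to all the $\xi_i^+$ must vanish. So the map
$(a,y)\mapsto(d^*a,\,d^+a+jy)$ is onto. Choose a bounded right inverse sending $(0,jy)$ to $(0,y)$ for all $y\in\rr^b$.
Such inverses form an affine space, so they can be chosen smoothly over $T^2$. Applying the inverse to $(0,\zeta)$ defines $G_P\zeta$ and $\pi_P\zeta$.

On the end, $G_P\zeta$ solves an equation $\partial_\tau a+\mathcal La=0$, with $\mathcal L$ self-adjoint and elliptic. Take $\delta$ smaller than
the absolute value of every non-zero eigenvalue of $\mathcal L$. Then $G_P\zeta$ has no growing modes, which gives the uniform bound.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:excision}]
Insert a neck $[-T,T]\times S^1\times S^2$ into each manifold in \eqref{eq:four}, with $N$ or $\overline Q_0$ on the left.
Call the complement of the neck and the collars the \emph{core}. If $d^+a=\sigma(\varphi)+\eta$ on the core, then
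\eqref{eq:weitz} gives
\begin{equation}\label{eq:core}
\tfrac12\Delta|\varphi|^2\le(R^2-|\varphi|^2)\,|\varphi|^2\quad\text{on the core},
\end{equation}
with $R\ge1$ independent of $T$. We shall connect $\Phi_{X'}\times\Phi_{S^1\times S^3}$ to $\Phi_X\times\Phi_Z$
through maps with the following property, for $T$ large:
\begin{equation}\label{eq:gap}
\text{every zero with }\sup|\varphi|\le4R\text{ has }\sup|\varphi|\le R .
\end{equation}
These maps are models on $\cU=\{\sup|\varphi|<2R\}$. Indeed, in each of them $a$ has one more derivative than $\zeta$, so
\eqref{eq:gap} and elliptic regularity make the zero set in $\cU$ compact. The $\rr^b$-component at $\varphi=0$ will always be
$e_1$, so no zero lies on the zero section. The first two steps are applied to all four models.

\smallskip
\emph{Step 1: cutting off the quadratic term.}
Let $\chi$ be a function with values in $[0,1]$, equal to $1$ on the core and supported in the interiors of the pieces.
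Deform $\zeta$ linearly to $\chi\sigma(\varphi)+\eta$. For any zero of this homotopy,
\eqref{eq:core} holds, and \eqref{eq:weitz} gives $\Delta|\varphi|^2\le-|\varphi|^2$ on the neck and the collars.
So a positive maximum of $|\varphi|$ lies in the core, and $\sup|\varphi|\le R$.

\smallskip
\emph{Step 2: separating the pieces.}
Now $\zeta=\sum_P\zeta_P$, where $\zeta_P$ is supported in the piece $P$. Let $\beta_P$ be a cut-off function equal to $1$ on $P$,
supported in $P$ and the adjacent third of the neck, with $|d\beta_P|\le C/T$. Deform $(G,\pi)$ linearly to
\[
G'\zeta=\sum_P\beta_P\,G_P\zeta_P,\qquad\pi'\zeta=\sum_P\pi_P\zeta_P .
\]
By \eqref{eq:split} and Lemma \ref{lem:cylinder}, at a zero of the map with parameter $s$ we have
\[
d^+a=\zeta+s\sum_P(d\beta_P\wedge G_P\zeta_P)^+ .
\]
The last term is supported in the neck. If $\sup|\varphi|\le4R$, it is at most $C'/T$, with $C'$ independent of $T$.
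For $T$ large, \eqref{eq:weitz} therefore gives
\begin{equation}\label{eq:neck}
\Delta|\varphi|^2\le-\tfrac14|\varphi|^2\quad\text{on the neck and the collars}.
\end{equation}
Together with \eqref{eq:core}, this proves \eqref{eq:gap}.

\smallskip
\emph{Step 3: permuting the necks.}
After Step 2 the nonlinear terms vanish for $|\tau|\le T/3$. On each side of this region they depend only on the piece on that side and on the
restriction of $\varphi$ to it. Regard a spinor on the two necks of $X'\sqcup(S^1\times S^3)$, or of $X\sqcup Z$, as a pair
$(\varphi_1,\varphi_2)$ of spinors on one neck. Choose a path $S(\tau)$ in $U(2)$ which is the identity for $\tau\le-T/3$
and exchanges the coordinates for $\tau\ge T/3$. Multiplication by $S$ on the necks, and the identity on the four pieces,
identifies spinors on $X'\sqcup(S^1\times S^3)$ with spinors on $X\sqcup Z$. This identification matches the nonlinear terms.
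It turns the Dirac operator of $X\sqcup Z$ into $D+d\tau\cdot S^{-1}\dot S$. We use the homotopy
\[
D+s\,d\tau\cdot S^{-1}\dot S,\qquad s\in[0,1],
\]
keeping the nonlinear terms fixed.

For $|\tau|\le T/3$, this is the Dirac operator coupled to the unitary connection $d+s\,S^{-1}\dot S\,d\tau$, which is flat.
Hence, for a zero with $\sup|\varphi|\le4R$, the function $|\varphi_1|^2+|\varphi_2|^2$ satisfies \eqref{eq:neck} on the whole neck.
By the maximum principle,
\[
|\varphi_1|^2+|\varphi_2|^2\le32R^2\,\frac{\cosh(\tau/2)}{\cosh(T/2)} .
\]
For $T$ large, this is less than $R^2$ when $|\tau|\le T/3$. A maximum of $|\varphi|$ exceeding $R$ would thus occur outside this region,
where \eqref{eq:core} and \eqref{eq:neck} exclude it. So \eqref{eq:gap} holds. Our identification changes $\sup|\varphi|$ by a factor of at
most $\sqrt2$. By \eqref{eq:gap}, the domains $\cU$ for the two disjoint unions therefore contain the same zeros.

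\smallskip
We have shown that $\kk(\Phi_{X'}\times\Phi_{S^1\times S^3})=\kk(\Phi_X\times\Phi_Z)$. Finally, deform the metric on $S^1\times S^3$ to the standard
one, and $A_0$ to the spin connection twisted by a connection on $\Lambda$. Then $F_0=0$ and the scalar curvature is positive, so
$\Phi_{S^1\times S^3}$ is trivial. The theorem follows from \eqref{eq:trivial}.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}
We first prove Theorem \ref{thm:formula}. By Lemma \ref{lem:vanish}, only (a) remains. Let $f$ and $f'$ be as in
\S\,\ref{sec:loops}. Both restrict to diffeomorphisms of $N$ which are the identity near $\partial N$.

\begin{lemma}\label{lem:f}
$\kk_\s(\cX_f)=\frac12\langle c_1(\s),A\rangle\bmod2$.
\end{lemma}

\begin{proof}
The extension of $f$ to $N\cup Q_0$ is the end of the isotopy extending $e_u$. This isotopy trivializes its mapping torus,
and we take the constant extension of $\s$. In this trivialization the $(u,t)$-torus represents $\pm A$. The determinant line
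restricts to $\Lambda^2$ on it, so
\[
d=\deg\Lambda=\pm\tfrac12\langle c_1(\s),A\rangle .
\]
The model $\Phi_X$ is homotopic to a constant one whose zeros are an odd number of regular orbits
$S^1\varphi_1,\dots,S^1\varphi_r$. Take $\Phi_Z$ as in Lemma \ref{lem:local}. The moduli space of $\Phi_X\times\Phi_Z$ is then
\[
M=\coprod_{k=1}^r\{\varphi_k\}\times\Phi_Z^{-1}(0).
\]
The $r$ copies of the zero section form the moduli space of $\Phi_X$, and they contribute $\kk(\Phi_X)=0$. By Lemma \ref{lem:local}(a), the first homology of
each torus $\{\varphi_k\}\times T_i$ is an orthogonal summand of $\ker p_*$. Along this torus, $\varphi_k$ trivializes $L$, and the
part of \eqref{eq:stable} coming from $X$ is constant. Use the translation-invariant spin structure on $T^2$ and the constant square root
of $\det(\ind D)$, which is trivialized by the invertible linear part of $\Phi_Z$. The torus then has the spin structure of
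Lemma \ref{lem:local}(b), and contributes $1$. So $\kk(\Phi_X\times\Phi_Z)=r|d|\equiv d\bmod 2$. Now apply Theorem \ref{thm:excision}.
\end{proof}

\begin{lemma}\label{lem:fprime}
$\kk_\s(\cX_{f'})=0$.
\end{lemma}

\begin{proof}
On $X'$ the map $f'$ is isotopic to $f$, so it preserves $\s$ and acts trivially on $H^2(X';\rr)$. Since $f'$ is supported outside $O'$,
the identification $X'\cong X$ takes it to its extension to $N\cup Q_0$. So \S\,\ref{sec:excision} applies. The mapping torus contains $S^1\times O$,
where the $(u,t)$-torus is null-homologous. Hence $d=0$, and $\Phi_Z$ is homotopic to a trivial model. By Theorem \ref{thm:excision} and
\eqref{eq:trivial}, $\kk_\s(\cX_{f'})=\kk(\Phi_X)$. This vanishes because $\Phi_X$ is pulled back from the $u$-circle.
\end{proof}

The isotopy $f_s$ gives a homotopy between the classifying maps of $\cX_f$ and $\cX_{f'}$ over the $1$-skeleton of $T^2$.
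The obstruction to extending it over the $2$-cell is the loop of commutators \eqref{eq:loop}. So there is an $X$-bundle over
\[
C=(T^2\times[0,1])-(\text{open ball})
\]
which restricts to $\cX_f$, $\cX_{f'}$ and $\cX_{\ell_A}$ on the three boundary components. Its monodromy is generated by $f$ and $\psi$, and
$H^3(C;\zz)=0$, so it has an admissible model. The homology of $C$ is torsion-free, and $H_2(C;\zz)$ is generated by the two boundary tori, on
which $c_1(\ind D)$ is even. So $\det(\ind D)$ has a square root. Lemmas \ref{lem:bordism}, \ref{lem:f} and \ref{lem:fprime} give
\[
\kk_\s(\ell_A)=\kk_\s(\cX_f)+\kk_\s(\cX_{f'})=\tfrac12\langle c_1(\s),A\rangle\bmod 2 ,
\]
and Theorem \ref{thm:formula} is proved.

\smallskip
Now let $(X,\omega)$ satisfy \eqref{eq:assumptions}, and let $\s$ be its canonical spin$^c$ structure. Choose a class $A$ in the image of $\pi_2(X)$ on which
$c_1(\s)$ is not divisible by $4$. Doubling $A$ if necessary, we may assume $\langle c_1(\s),A\rangle\equiv2\bmod4$. Then $A^2$ is even, and
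$\kk_\s(\ell_A)=1$. A loop in $\Symp(X,\omega)$ gives a bundle with cohomologous fiberwise symplectic forms, so $\kk_\s$ vanishes on it.
This proves Theorem \ref{thm:main}.

For Corollary \ref{cor:bundle}, let $A$ be twice a class of odd square in the image of $\pi_2(X)$. Then $\frac12\langle c_1(\s),A\rangle$ is odd for
\emph{every} spin$^c$ structure $\s$. If $\cX_{\ell_A}$ had fiberwise symplectic forms, their canonical spin$^c$ structure would be odd, and
parts (a) and (b) of Theorem \ref{thm:formula} would contradict each other. Finally, a compact complex surface with $b_1=0$ is K\"ahler. As in \cite{Sm}, Kodaira-Spencer
stability and a partition of unity would turn a fiberwise complex structure into a family of K\"ahler forms. So there is no such structure either. \qed

\end{document}
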